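\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newenvironment{prf}{{\em Proof:}}{\hfill{$\Box$}\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\epsilon}
\newcommand{\ups}{\upsilon}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\nn}{\mathbf n}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1}.}

\begin{document}

\title{\bf On finite time blow-up for the 3D viscous Primitive Equations without heat diffusion}
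\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finite time blow-up is proved for the 3D Primitive Equations with full viscosity and no heat diffusion in a horizontally periodic channel. The initial data are $C^\infty$, and there is no force and no heat source. The temperature and the gradient of the horizontal velocity remain bounded, while the Lipschitz norm and the $H^2$ norm of the temperature do not. Global well-posedness is known as soon as heat diffuses horizontally or vertically. The result shows that diffusion cannot be dropped altogether, and that the $H^2$ bounds for the diffusive equations cannot be uniform in the diffusivity.

\medskip\noindent
{\bf Keywords:} 3D viscous Primitive Equations, zero diffusivity, finite time blow-up.

\noindent{\bf MSC:} 35B44, 35Q35, 35Q86, 76D03.
\end{abstract}

\section{Introduction}

Let $\Omega=\T^2\times(0,1)$, with points $(x,z)$. Any other constant depth reduces to this one by scaling. We study the following Primitive Equations (PEs).

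\noindent{\em Horizontal momentum:}
\begin{equation}\label{e:v}
 v_t+(v\cdot\nabla)v+wv_z+\nabla p+fv^\perp-\nu\Delta v-\mu v_{zz}=0;
\end{equation}
{\em Hydrostatic balance and incompressibility:}
\begin{equation}\label{e:h}
 p_z+\theta=0,\qquad \nabla\cdot v+w_z=0;
\end{equation}
{\em Transport of heat:}
\begin{equation}\label{e:t}
 \theta_t+v\cdot\nabla\theta+w\theta_z=0.
\end{equation}
Here $v$ and $w$ are the horizontal and vertical velocities, $p$ is the pressure and $\theta$ is the temperature. The operators $\nabla$, $\Delta$ and $\dv$ are horizontal, and $\nabla_3$, $\dv_3$ act in all three variables. The viscosities $\nu,\mu>0$ and the Coriolis parameter $f\in\R$ are arbitrary constants. The boundary conditions are
\begin{equation}\label{e:bc}
 v_z=0,\quad w=0\qquad\mbox{at } z=0,1 .
\end{equation}

The mathematical theory of the PEs begins with Lions, Temam and Wang \cite{LTW}. With a full diffusion term in \eqref{e:t}, strong solutions are global, by Cao and Titi \cite{CT07} and Kobelkov \cite{Kob}; see also \cite{KZ}. For that system Ju \cite{Ju} obtained time-uniform $H^2$ bounds and the global well-posedness of $z$-weak solutions.

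Much later work asks how much of the dissipation is needed. Vertical diffusion alone suffices \cite{CT12,CLT1}, and so does horizontal diffusion alone \cite{CLT2,LY,WZ}. In both cases the vertical viscosity can also be removed \cite{CLT3,CLT4}; see the survey \cite{LT}. Without any viscosity, smooth solutions can blow up \cite{CINT,Wong}. For the viscous system without diffusion, the available results concern local well-posedness and the stability or instability of stratified states \cite{LWD,LW,FLMW}. To our knowledge, it has been open whether smooth solutions of \eqref{e:v}--\eqref{e:bc} are global.

We answer this question in the negative. Our main result, Theorem~\ref{t:main}, gives $C^\infty$ initial data and a time $T<\infty$ such that the solution is smooth on $[0,T)$ and
\[
 \limsup_{t\uparrow T}\|\nabla\theta(t)\|_\infty=\limsup_{t\uparrow T}\|\theta(t)\|_{H^2}=\infty .
\]
The temperature can be taken arbitrarily small in $L^\infty$. The construction is three-dimensional and the data are special. We make no claim about the 2D equations, lateral walls or generic data.

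The mechanism is as follows. At a small horizontal scale $\delta$ one has $\nu w_{zz}\approx\theta$. Consider a sheet of temperature with thickness $\delta$ and amplitude somewhat larger than $\delta$. Where it is vertical, it creates a large horizontal gradient of $w$ in the whole water column. A shear flow tilts the sheet at once. However, a suitably twisted sheet is vertical, at each time, exactly above or below a given particle moving at another depth. Near that particle the gradient of $w$ and the shear form a strong hyperbolic point. It compresses a very small smooth bump of temperature into a much thinner sheet. A final impulse, with finitely many adjustable parameters, gives the new sheet the required twist. The two depths then exchange roles.

The general plan, an infinite sequence of layers each amplified by the flow of the preceding ones, is due to C\'ordoba and Mart\'inez-Zoroa \cite{CM}, who treated the porous media equation with a source; see also \cite{ABC}. Zheng \cite{Zheng} and Dai \cite{Dai} removed the source for that equation by placing all the layers in the initial data, as we do. Those works rely on an instability that increases the amplitude of a wave. Here each layer is only compressed, and the work lies in keeping it aligned with a particle at a different depth. The unknown $R$ in Section~\ref{s:pre} is a vertically integrated form of one used in \cite{CLT4}.

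Section~\ref{s:pre} contains the notation and three lemmas. Section~\ref{s:ind} sets up the induction. Section~\ref{s:add} shows that one generation of sheets can be added to a solution. Section~\ref{s:next} shows that this generation can prepare the next one. Section~\ref{s:blow} proves the main theorem.

\section{Preliminaries}\label{s:pre}

Put $u=(v,w)$ and $\cL=\nu\Delta+\mu\partial_z^2$. All our temperatures vanish near $z=0,1$. We extend $v$ evenly and $w,\theta$ oddly to functions of period $2$ in $z$. The symbol $\partial^j$ stands for the derivatives of order $j$ in $(t,x,z)$.

Let $G=(-\partial_z^2)^{-1}$ on odd functions. On $(0,1)$ its kernel is $\min(z,z')(1-\max(z,z'))$. For $\cS\subset\Omega$, let $|\cS|_x$ be the length of the part of $\cS$ in the column over $x$. Then
\begin{equation}\label{e:G}
 |G\phi(x,z)|\le\|\phi\|_\infty\,|\supp\phi|_x .
\end{equation}

To start the construction we use an auxiliary system on a short interval $[-T_0,T_0]$:
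\begin{equation}\label{e:aux}
 v_t+\dv_3(u\otimes v)+fv^\perp+\nabla p-\cL v=F,\quad p_z=-\chi(t)\theta,\quad \dv_3u=0,\quad \theta_t+u\cdot\nabla_3\theta=0 .
\end{equation}
Here $\chi$ is a fixed smooth function, equal to $0$ for $t\le-T_0/2$ and to $1$ for $t\ge0$. The smooth force $F$ acts only during a short time after $t=0$. The initial time of the main theorem will be chosen after $F$ has been switched off.

\begin{lemm}\label{l:loc}
(a) Smooth data give a unique local smooth solution of \eqref{e:aux}. It depends continuously on the data in $C^\infty$, and it continues as long as $\|\nabla_3u\|_\infty+\|\nabla_3\theta\|_\infty$ is bounded.

(b) Let $(v,\theta)$ be a smooth solution of \eqref{e:v}--\eqref{e:bc} on $[0,T']$, with $\theta=0$ near $z=0,1$. Let $(v^\kappa,\theta^\kappa)\in L^\infty(0,T';H^2)$ have the same data and solve the same equations, with $\kappa(\Delta+\partial_z^2)\theta^\kappa$ on the right of \eqref{e:t}. Here $\kappa\ge0$, and $\theta_z^\kappa=0$ at $z=0,1$ if $\kappa>0$. Then $\|(v^\kappa-v,\theta^\kappa-\theta)(t)\|_2\le C\kappa$ on $[0,T']$.
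\end{lemm}

\begin{prf}
We have $\|w\|_{H^m}\le C\|\nabla v\|_{H^m}$, which the viscosity absorbs. The usual commutator estimate therefore gives, for $y=\|(v,\theta)\|_{H^m}^2$,
\[
 y'+c\|\nabla_3v\|_{H^m}^2\le C_m\big(1+\|\nabla_3u\|_\infty+\|\nabla_3\theta\|_\infty\big)^2y+\|F\|_{H^m}^2 .
\]
For a difference $(\tilde u,\tilde\theta)$ of two solutions, the terms $\tilde u\cdot\nabla_3v$, $\tilde u\cdot\nabla_3\theta$ and the buoyancy are absorbed in $L^2$ in the same way. In (b) there is one additional source, $\kappa(\Delta+\partial_z^2)\theta$. The Galerkin method and Gronwall's inequality give both statements.
\end{prf}

Next we isolate the only singular part of the velocity. Define
\begin{equation}\label{e:R}
 R=w+\nu^{-1}\chi G\theta,\qquad r=(v,R),\qquad |r|=\|v\|_{C^{1/4}}+\|R\|_\infty .
\end{equation}

\begin{lemm}\label{l:reg}
Consider smooth solutions of \eqref{e:aux} with the same $F$, whose velocities equal a fixed shear flow near $t=-T_0$. Suppose that $\|u\|_\infty,\|\theta\|_\infty,\|v\|_{C^{1/4}}\le C_0$ and that $T_0$ is small in terms of $C_0$. With all suprema taken over $[-T_0,t]$, two such solutions satisfy
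\[
 |r-\bar r|(t)\le C\sup\|\theta-\bar\theta\|_6 .
\]
For $j\ge1$, each of them satisfies $|\partial^jr|(t)\le C\sup\|\partial^j\theta\|_6+C_j\sup Q_j$, where
\[
 Q_j=1+\|F\|_{C^{j+2}}+\sum_{0<l<j}\Big(\|\partial^l\theta\|_6+\big(\|\partial^lu\|_\infty+|\partial^lr|\big)\big(\|\partial^{j-l}\theta\|_6+|\partial^{j-l}r|\big)\Big).
\]
\end{lemm}

\begin{prf}
Let $\mathbb P$ be the projection onto fields with divergence-free vertical average. It is bounded on $L^6$. Apply $\mathbb P$ and $G\partial_z\dv$ to the momentum equation. Since $G\partial_z\dv v=w$ and $\nu G\Delta\theta=\cL G\theta+\mu\theta$, we obtain
\begin{align*}
 (\partial_t-\cL)v&=\mathbb P\Big[\chi\nabla\!\int_0^z\theta-\dv_3(u\otimes v)-fv^\perp+F\Big],\\
 (\partial_t-\cL)R&=\nu^{-1}\big[\mu\chi\theta+\chi'G\theta-\chi G\dv_3(u\theta)\big]+\dv(wv)\\
 &\qquad-G\partial_z\dv\big[\dv(v\otimes v)+fv^\perp-F\big].
\end{align*}
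The operators $\nabla_3e^{t\cL}:L^6\to C^{1/4}$ and $\nabla^2e^{t\cL}:C^{1/4}\to L^\infty$ have norm $O(t^{-7/8})$. Take a difference or a derivative of the two equations, use Duhamel's formula, and express $w$ by \eqref{e:R}. The terms of top order in $r$ carry a factor $C(C_0)T_0^{1/8}$, independent of $j$, and are absorbed.
\end{prf}

The {\em propagator} along a trajectory of $u$ is the solution operator of the linearized equation $\dot Y=(\nabla_3u)Y$ from a time $t_1$ to a time $t_2\ge t_1$. A bound for propagators always includes the same bound for their inverses.

\begin{lemm}\label{l:el}
(a) Suppose that a linear system $\dot Y=P(t)Y$ has propagators bounded by $D\Lambda(t_2)/\Lambda(t_1)$, and that $\int|\tilde P-P|\,dt\le1/(2D)$. Then $\tilde P$ has propagators bounded by $2D\Lambda(t_2)/\Lambda(t_1)$.

(b) Let $\phi$ be a map on an interval or a rectangle, with side lengths and $C^2$ norm at most $D$, where $D\ge1$. For $0<\alpha\le1$, the set $\{|\phi|\le\varrho,\ |\nabla\phi|\ge\alpha\}$ has measure at most $CD^{C}\varrho/\alpha^2$.
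\end{lemm}

\begin{prf}
Part (a) is Duhamel's formula. For (b), divide the domain into cubes of side $c\alpha/D$. On each cube that meets the set, one partial derivative of one component has modulus at least $c\alpha$.
\end{prf}

By {\em interpolation} we mean the following inequality on a box with sides at least $\delta$. If $|\phi|\le a_0$ and $\delta^J|\partial^J\phi|\le a_1$ with $a_0\le a_1$, then $\delta^j|\partial^j\phi|\le C_Ja_0^{1-j/J}a_1^{j/J}$ for $j\le J$.

\section{The induction scheme}\label{s:ind}

\noindent{\bf The shear flow.}
Let $v_b(t,z)$ solve $\partial_tv_b+fv_b^\perp=\mu\partial_z^2v_b$ with $v_b(0,z)=(\cos2\pi z,\cos\pi z)$. We call $z=1/4$ and $z=3/4$ the two {\em levels}. At $t=0$ the velocities at the levels are $(0,\pm1/\sqrt2)$, and the first component of $\partial_zv_b$ is $\mp2\pi$. Thus the shear at either level is transversal to the relative velocity of the levels.

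Fix $c_0$ and $T_0$ so small that Lemma~\ref{l:reg} applies and that these values change by less than $1/100$ whenever $|t|\le T_0$, the height is within $c_0$ of a level, and $v_b$ is replaced by a field within $c_0$ of it in $C^1(\Omega)$. All our solutions start from $v_b$ at $t=-T_0$. By (C2) below they remain this close to $v_b$ and have $|w|\ll c_0$, so trajectories that start near a level stay near it.

\medskip\noindent{\bf Parameters.}
Stage $k\ge0$ has a thickness $\delta=\delta_k$ and an odd integer $q=q_k\ge2001$. A prime refers to stage $k+1$ and a subscript $-$ to stage $k-1$. We require $q'\in\{q,q+2\}$ and put
\begin{gather*}
 \tau=\delta^{1/(2q)},\quad b=\tau^{1000},\quad \beta=\tau^{50},\quad A=\delta\tau^{-4},\quad W=\tau^{-1/4},\quad n=5(q+2),\\
 \eps=e^{-(\log1/\delta)^{1/2}},\quad K=e^{(\log1/\delta)^{9/10}},\quad \rho=\frac4{\eps\tau},\quad \delta'=e^{-1/\eps}.
\end{gather*}
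The sheets of stage $k$ have amplitude about $A$. They start with thickness $b$, end with thickness $\delta$, and act during a time $\tau$, producing the stretching rate $\rho$. We also put
\[
 S=(1-500/q')/\eps,\qquad s_1=S+4,\qquad d=\eps^{N_1},
\]
where $N_1=N_1(q)$ is fixed in Section~\ref{s:next}. Note that $e^S=b'/\delta'$ and $b\ge\delta^{1/4}$.

Constants may depend on $q$. We write $a\pl a_1$ if $a\le K^Ca_1$, and $o(1)$ refers to $\delta\to0$ with $q$ fixed. Every power of $K$ is smaller than every negative power of $\delta$. The recursion for $\delta_k$ gives
\begin{equation}\label{e:tower}
 \eps^{-1}\pl1,\qquad \delta_{k-1}^{-1}\pl1,\qquad \exp(\delta_{k-2}^{-1})\pl1 .
\end{equation}
Here $\delta_{-1}$ is a fixed small constant. All statements below assume that $\delta_{\max(k-2,0)}\le\delta_*(q_k)$, for a sufficiently small $\delta_*(q)$.

A {\em program} is a list of smooth functions $E_1,\dots,E_n$ of $(s,\xi)$. They are supported in $\{1\le s\le s_1+d/16,\ |\xi|\le K\}$, and their derivatives of each order $j$ are bounded by $C_jK^{C(1+j)}$. The program prescribes the vertical velocity that stage $k$ is to produce.

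\medskip\noindent{\bf Hypotheses at stage $k\ge1$.}
Let $(\bar u,\bar\theta)$ be the solution of stage $k-1$, and let $\bar\Phi_t$ be its flow from time $-T_0$. Its initial temperature is a sum $\vartheta_1+\dots+\vartheta_{k-1}$ of {\em seeds}. We say that stage $k$ is {\em prepared} if the following properties hold for $t\le t_*+\tau$.

\begin{itemize}
\item[(P1)] There are a time $t_*=t_k$, a trajectory $(X(t),Z(t))$ of $\bar u$ near one level, and a height $z_*$ near the other level. We have $\bar\theta=0$ for $|t-t_*|\le\delta_-$, $|x-X(t_*)|\le\delta_-$. There are numbers $H$ and $\varsigma_1,\dots,\varsigma_n$ with $K^{-1/2}\le|H|\le1$, $\varsigma_1=0$ and $|\varsigma_j-(j-1)|\le1/10$.
\end{itemize}
Put $\sigma=\bar v_z(t_*,X,Z)$ and $U=\dot X(t_*)-\bar v(t_*,X,z_*)$. These vectors are uniformly independent. We use the coordinates
\begin{equation}\label{e:coord}
 s=\rho(t-t_*),\quad x=X(t)+\delta(\xi\sigma+yU),\quad z=Z(t)+\rho\delta\ups,\quad \eta=Hy,
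\end{equation}
and the box $\cB=\{0\le s\le\rho\tau,\ |\xi|,|y|,|\ups|\le K\}$. For a program, we set
\[
 E(s,\xi,\eta)=\sum_{j=1}^nE_j(s,\xi+\varsigma_j\eta).
\]
\begin{itemize}
\item[(P2)] There are a compact set $\cA$ near the level of $z_*$ and a nondecreasing function $1\le\Lambda(t)\le b/\delta$, equal to $1$ for $t\le t_{k-1}$. Along the trajectories of $\bar u$ from $\cA$, the propagators are $\pl\Lambda(t_2)/\Lambda(t_1)$.

\item[(P3)] The $b^{1/2}$-neighbourhood $\cS(t)$ of $\bar\Phi_t\cA$ has volume at most $\beta^6$, and
\begin{equation}\label{e:cross}
 \int|\cS(t)|_{Y(t)}\,dt\le\beta
\end{equation}
for every horizontal curve $Y$ that stays within $b^{1/2}$ of the projection of a trajectory of $\bar u$ from $\cA$ or from the support of an earlier seed. The same bound holds for the integral over $t\le t_*-\delta_-^{1/2}$ if $|Y(t_*)-X(t_*)|\le W\delta$ and $|\dot Y-\dot X|\le1/10$.

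\item[(P4)] For $t\ge t_*-\delta_-^{1/2}$, the set $\bar\Phi_t\cA$ meets the columns $|x-X(t)|\le W\delta$ only if $1/2\le s\le s_1+d/8$.

\item[(P5)] Each program has a smooth seed $\vartheta_k$, which depends linearly on it. The $K^{-C}b$-neighbourhood of its support lies in $\cA$, and $|\nabla_3^j\vartheta_k|\le C_jK^{C(1+j)}Ab^{-j}$ for all $j$. The transported seed $\hat\theta=\vartheta_k\circ\bar\Phi_t^{-1}$ satisfies
\[
 |\nu^{-1}G\hat\theta+\rho^2\delta E|\pl\rho^2\delta\,\tau^{1/4}\quad\mbox{in }\cB .
\]
\end{itemize}

\noindent{\bf Conclusions at stage $k$.}
Let $(u,\theta)$ solve \eqref{e:aux} with initial temperature $\vartheta_1+\dots+\vartheta_k$. Write $\theta=\theta_{\rm old}+\theta_{\rm new}$, where $\theta_{\rm new}$ is $\vartheta_k$ transported by $u$. Put $M(t)=\Lambda(t)/b\le1/\delta$. We shall prove the following for $t\le t_*+\tau$.

\begin{itemize}
\item[(C1)] For $1\le j\le10^5q$,
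\[
 |\partial^jr|+\|\partial^j\theta_{\rm old}\|_\infty\pl M^{j-1},\qquad \|\partial^j\theta_{\rm new}\|_\infty\pl AM^j .
\]
In particular, the first derivatives of $u$ and $\theta$ are at most $\tau^{-5}$.

\item[(C2)] We have $|u-\bar u|+|\theta-\bar\theta|\pl A$ and $|\nabla_3(v-\bar v)|+|\nabla_3(\theta_{\rm old}-\bar\theta)|\le\tau$. Moreover,
\[
 |r-\bar r|+\|\theta_{\rm old}-\bar\theta\|_\infty+\|\theta_{\rm new}-\hat\theta\|_\infty\pl\delta\tau^{42}.
\]

\item[(C3)] Each trajectory of $u$ from the support of a seed stays within $b$ of the trajectory of $\bar u$ with the same starting point, and $\int|\nabla_3(u-\bar u)|\,dt\le\tau$ along it. Also $\supp\theta_{\rm new}(t)\subset\bar\Phi_t\cA$.

\item[(C4)] In $\cB$ the trajectories of $u$ solve
\begin{equation}\label{e:ode}
 \frac{d\xi}{ds}=\ups+e_1,\qquad\frac{dy}{ds}=e_2,\qquad\frac{d\ups}{ds}=E(s,\xi,\eta)+e_3 .
\end{equation}
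All derivatives of $e$ of order at most $20q$ in $(\delta\partial_t,\partial_\xi,\partial_y,\partial_\ups)$ are bounded by $\tau^{1/6}$.

\item[(C5)] If a trajectory of $u$ is within $K^2\delta$ of $(X,Z)$ at time $t_*$, then $\int_{-T_0}^{t_*}|\nabla_3u|\,dt\le\delta_-^{-1}$ along it.

\item[(C6)] We have $\theta=0$ in the columns $|x-X(t)|\le W\delta$ for $s>s_1+d/8$.
\end{itemize}

\noindent{\bf Stage $0$.}
Here $\theta=0$, and the program is carried out by the force. Take $\bar u=(v_b,0)$, $t_0=0$, $Z=1/4$, $z_*=3/4$, $H=1$, $\varsigma_j=j-1$ and $M=1/\delta$. Let $X$ be a trajectory of $v_b$ at the height $Z$.

Integrate each $E_j$ twice in its last argument, and cut off at distance $K^2\delta$ from $X(t)$. This gives $\Psi(t,x)$ with $\Delta\Psi=\rho^2\delta E$ in $\cB$ and $|\partial^j\Psi|\pl\rho^2\delta^{3-j}$. Let $\phi(z)$ be smooth, odd, $2$-periodic and equal to $1$ near $1/4$. Put
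\[
 v=v_b-\phi'\nabla\Psi,\qquad w=\phi\Delta\Psi,
\]
and define $F$ by \eqref{e:aux} with $p=0$. Then $F=0$ unless $1\le s\le s_1+d/16$. We have $|\partial^jv|\pl\delta^{1-j}$ and $|\partial^jw|\pl A\delta^{-j}$ for $j\ge1$, and $u$ is as close to $\bar u$ as in the first line of (C2). Also (C4)--(C6) hold. These are the only properties of stage $0$ that will be used. Once its program has been chosen, $F$ is fixed.

\section{Adding a generation of sheets}\label{s:add}

The new sheets have a gradient of size $\tau^{-4}$. By \eqref{e:cross}, however, the particles that carry temperature spend very little time in their columns. For this reason the new sheets are almost passive.

\begin{thrm}\label{t:add}
Suppose that the earlier stages have been constructed and that stage $k\ge1$ is prepared. For every program, the solution exists and is smooth up to $t_*+\tau$, and it satisfies (C1)--(C6).
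\end{thrm}

\begin{prf}
Write $\theta=\theta_0+\theta_1+\theta_2$, where the three terms come from $\vartheta_1+\dots+\vartheta_{k-2}$, from $\vartheta_{k-1}$ and from $\vartheta_k$. Some of them vanish if $k\le2$. Define $\bar\theta_0,\bar\theta_1$ in the same way for $\bar u$, and put $\bar\theta_2=\hat\theta$. A trajectory of $u$ or $\bar u$ is {\em of type $i$} if it starts in the support of $\theta_i$. By (C1) at the preceding stage and \eqref{e:tower}, the derivatives of $\bar u$ and $\bar\theta_i$, $i=0,1$, of order at most $2\cdot10^4q$ are $\pl1$.

\step1 We argue by continuity. Suppose that (C3) holds up to some time, together with
\begin{equation}\label{e:boot}
 |u-\bar u|+|\nabla_3(v-\bar v)|+|\nabla_3(\theta_0-\bar\theta_0)|+|\nabla_3(\theta_1-\bar\theta_1)|\le\tau .
\end{equation}
Put $a=\delta_{k-2}^{-1}$. We use (P2) and (C3) at stages $k$ and $k-1$, (C1) at stage $k-2$, and Lemma~\ref{l:el}(a). They show that the propagators along trajectories of types $0$, $1$, $2$ are bounded, respectively, by
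\begin{equation}\label{e:prop}
 Ce^{a(t_2-t_1)},\qquad K_-^C\frac{\Lambda_-(t_2)}{\Lambda_-(t_1)},\qquad K^C\frac{M(t_2)}{M(t_1)} .
\end{equation}
Moreover,
\begin{equation}\label{e:grad}
 |\nabla_3\theta_0|\le a,\qquad|\nabla_3\theta_1|\le2\tau_-^{-5},\qquad|\nabla_3\theta_2|\pl AM\le\tau^{-4},
\end{equation}
and the same bounds hold for the $\bar\theta_i$.

Let $\phi_i$ be supported in $\supp\theta_i\cup\supp\bar\theta_i$, with $|\phi_i|\le N_i(t)$ and $N_i$ nondecreasing. Put $\phi=\phi_0+\phi_1+\phi_2$. By \eqref{e:G} and (P3) at stages $k-1$ and $k$,
\begin{equation}\label{e:basic}
 \|\phi\|_6\le C(N_0+\beta_-N_1+\beta N_2),\qquad
 \int^t|G\phi|\le\int^tN_0+\beta_-N_1+\beta N_2 .
\end{equation}
The second bound holds along trajectories of types $0$ and $1$. It holds along those of type $2$ if $\beta_-$ is replaced by $1$.

We shall meet twice the inequalities
\begin{equation}\label{e:sys}
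 N_0\le Ca\Big(\int^tN_0+\beta_-N_1+Y\Big),\qquad
 N_1\le K_-^C\tau_-^{-5}\Big(\int^tN_0+\beta_-N_1+Y\Big),
\end{equation}
with $Y$ nondecreasing. Since $K_-^C\tau_-^{-5}\beta_-\le1/2$, the second one gives $\beta_-N_1\le\int^tN_0+Y$. Gronwall's inequality and $e^{Ca}\pl1$ then give
\begin{equation}\label{e:sol}
 N_0+N_1\pl Y .
\end{equation}

\step2 We prove (C1), separately for $\theta_0$ and $\theta_1$, by induction on $j$. For $j=1$, we have $|\partial\theta_i|\le C|\nabla_3\theta_i|$. Thus \eqref{e:grad} and \eqref{e:basic} give $\|\partial\theta\|_6\pl1$, and Lemma~\ref{l:reg} applies.

Let $j\ge2$, and assume the bounds for $1\le l<j$. By \eqref{e:R} and \eqref{e:basic},
\[
 \|\partial^lu\|_\infty\pl\tau^{-4}M^{l-1},\qquad \|\partial^l\theta\|_6\pl M^{l-1},\qquad\int M^{1-l}|\partial^lu|\,dt\pl1,
\]
the last along trajectories of all three types. Since $M\ge\tau^{-4}$, it follows that $Q_j\pl M^{j-1}$.

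Differentiate the transport equation $j$ times. Along a trajectory, the tensor $\partial^j\theta_i$ evolves by the $j$th tensor power of the flow of space-time covectors. The sources are
\[
 \partial^ju\cdot\nabla_3\theta_i\qquad\mbox{and}\qquad\partial^lu\,\partial^{j+1-l}\theta_i,\quad2\le l\le j-1 .
\]
For a transported covector $(\omega,\mathbf k)$ the quantity $\omega+u\cdot\mathbf k$ is constant. Hence the flow of space-time covectors also obeys \eqref{e:prop}. Put
\[
 \Gamma=M^{j-1}(\Lambda_-e^{a(t+T_0)})^j,\qquad M^{j-1}\le\Gamma\pl M^{j-1},
\]
and define, with suprema over the past,
\[
 N_i=\sup\frac{\|\partial^j\theta_i\|_\infty}{\Gamma}\quad(i=0,1),\qquad \tilde N=\sup\frac{\|\partial^j\theta_2\|_\infty}{AM\Gamma}.
\]
The initial values and the sources with $l<j$ contribute $\pl1$ to each of these three quantities, by (P5) and the induction hypothesis.

For the top order source we use \eqref{e:R}, Lemma~\ref{l:reg} and \eqref{e:basic}, with $N_2=\tau^{-4}\tilde N$. In view of \eqref{e:prop} and \eqref{e:grad}, we obtain \eqref{e:sys} with $Y=\tau^{46}\tilde N+K^C$. For $\theta_2$ we obtain
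\[
 \tilde N\pl N_0+N_1+\tau^{46}\tilde N+1 .
\]
By \eqref{e:sol}, $\tilde N\pl\tau^{46}\tilde N+1$. Hence $\tilde N,N_0,N_1\pl1$, and Lemma~\ref{l:reg} bounds $\partial^jr$. This proves (C1).

\step3 Next we estimate differences. Both $\theta_i$ and $\bar\theta_i$ are transported from the same initial function. Therefore
\begin{equation}\label{e:diff}
 \|\theta_i-\bar\theta_i\|_\infty\le\max\big(\sup|\nabla_3\theta_i|,\sup|\nabla_3\bar\theta_i|\big)\,\sup\int|u-\bar u|\,dt,
\end{equation}
where the last supremum is over trajectories of type $i$. We have
\[
 \theta-\bar\theta=(\theta_0-\bar\theta_0)+(\theta_1-\bar\theta_1)+\theta_2,\qquad|\theta_2|\pl A .
\]
Let $N_i=\sup\|\theta_i-\bar\theta_i\|_\infty$ for $i=0,1$. Lemma~\ref{l:reg}, \eqref{e:basic} and \eqref{e:diff} give \eqref{e:sys} with $Y\pl\beta A=\delta\tau^{46}$. Consequently
\begin{equation}\label{e:small}
 N_0+N_1+|r-\bar r|+\sup\int|u-\bar u|\,dt\pl\delta\tau^{46},
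\end{equation}
with the supremum over all three types. Now \eqref{e:diff} gives $|\theta_2-\hat\theta|\pl\delta\tau^{42}$.

Interpolation between \eqref{e:small} and (C1) shows that the gradients of $r-\bar r$, $\theta_0-\bar\theta_0$ and $\theta_1-\bar\theta_1$ are $\pl\tau^{40}$. Thus
\begin{equation}\label{e:gu}
 |\nabla_3(u-\bar u)|\pl\tau^{40}+\tau^{-4}|\supp\theta_2|_x .
\end{equation}
By (P3), the integral of the right side along a trajectory of any type is $\pl\tau^{40}$.

The difference of two trajectories with the same starting point solves a linear system with source $u-\bar u$. Lemma~\ref{l:el}(a) applies to this system. So the difference is $\pl(b/\delta)\,\delta\tau^{46}$ for type $2$, and it is $\pl\delta\tau^{46}$ for the other types. If $\Phi_t$ is the flow of $u$, then differentiating $\bar\Phi_t^{-1}\Phi_t$ in $t$ and using (P2) gives
\[
 |\bar\Phi_t^{-1}\Phi_t-{\rm id}|\pl b\tau^{46}\quad\mbox{on }\supp\vartheta_k .
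\]
By (P5) these points stay in the interior of $\cA$.

We have now strictly improved \eqref{e:boot} and (C3). By Lemma~\ref{l:loc} the solution reaches $t_*+\tau$, and (C1)--(C3) hold.

\step4 Property (C6) follows from (P1), (P4) and (C3).

For (C5), follow the trajectory backwards from $t_*$ for a time $\delta_-^{1/2}$. As long as it is within $W\delta$ of $X$, its column is free of $\theta_2$ by (P4), so $|u-\bar u|\pl\delta\tau^{46}$ there. Since $|\nabla_3\bar u|\le\tau_-^{-5}$, Gronwall's inequality keeps the trajectory within $CK^2\delta\ll W\delta$ of $(X,Z)$. At earlier times the last statement of (P3) applies. By \eqref{e:gu},
\[
 \int_{-T_0}^{t_*}|\nabla_3u|\,dt\le\tau_-^{-5}+1\le\delta_-^{-1}.
\]

\step5 It remains to prove (C4). Put $\tilde u=u-\bar u$. By Taylor's formula around $(X,Z)$, the field $\bar u$ contributes $(\ups,0,0)$ to \eqref{e:ode}, with an error $\pl\tau$ in all the required derivatives. The remaining errors are components of
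\[
 \tilde v/(\rho\delta)\qquad\mbox{and}\qquad \tilde w/(\rho^2\delta)-E .
\]
By (C2) and (P5) they are $\pl\tau^{1/4}$. Their derivatives of order $J=10^4q$ in $\delta\partial$ are $\pl\tau^{-2}$, by (C1). Interpolation gives the bound $\tau^{1/5}$ for the derivatives of order at most $20q$ that do not involve $\ups$.

The derivative $\partial_\ups=\rho\delta\partial_z$ needs more care, because $\rho$ is large. Write $\phi\in\cO(B)$ if $|\partial^l\phi|\pl B\delta^{-l}$ for all $l$ up to a large multiple of $q$. By (C1) and (C2), $\tilde u\in\cO(A)$. Consider the region
\[
 |t-t_*|\le\delta_-/2,\qquad|x-X(t_*)|\le\delta_-/2,\qquad|z-Z(t_*)|\le c_0 .
\]
Both $\theta$ and $\bar\theta$ vanish there. We claim that, on nested smaller regions and for $j\le20q$,
\begin{equation}\label{e:z}
 \partial_z^j\tilde w\in\cO(A\delta^{-j/2}),\qquad\partial_z^{j+1}\tilde v\in\cO(A\delta^{-j/2}).
\end{equation}

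Suppose that $\partial_z^i\tilde u\in\cO(A\delta^{-i/2})$ for $i\le j$. The pressures do not depend on $z$ in the region, so
\[
 (\partial_t-\cL)\partial_z^{j+1}\tilde v=-\partial_z\dv_3\partial_z^j(u\otimes v-\bar u\otimes\bar v)-f\partial_z^{j+1}\tilde v^\perp .
\]
Multiply $\partial_z^{j+1}\tilde v$ by a cutoff at scale $c\delta_-$. The right side of its equation becomes a sum of space derivatives, of order at most two, of functions in $\cO(A\delta^{-j/2})$. The heat kernel satisfies
\[
 \Big\|\int^te^{(t-t_1)\cL}\nabla_3^2g\,dt_1\Big\|_\infty\le C\log(1/\delta)\,\sup\big(\|g\|_\infty+\delta\|\nabla_3g\|_\infty\big).
\]
This gives the second bound in \eqref{e:z}, at the cost of one derivative in the definition of $\cO$. It follows that
\[
 \partial_z^{j+2}\tilde w=-\dv\partial_z^{j+1}\tilde v\in\cO(A\delta^{-1-j/2}).
\]
Interpolating in $z$ between this and $\partial_z^j\tilde w$ gives the first bound for $j+1$. Thus \eqref{e:z} follows by induction.

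By \eqref{e:z}, every derivative of the remaining errors that involves $\ups$ is $\pl A\delta^{-1/2}\le\delta^{1/4}$. This proves (C4).
\end{prf}

\section{Preparing the next generation}\label{s:next}

\begin{thrm}\label{t:next}
Let $k=0$, or let stage $k$ be prepared. There is a program whose solution prepares stage $k+1$, with $t_{k+1}=t_k+(s_1+d)/\rho$.
\end{thrm}

\begin{prf}
Write $t'=t_{k+1}$. We use $O'(\cdot)$ and $\pl'$ for bounds up to powers of $K'$. By \eqref{e:tower}, these absorb all powers of $1/\delta$ and the factor $\exp(\delta_-^{-1})$. In particular, they absorb the changes of coordinates \eqref{e:coord}. Smoothness norms below are of order $N=10q$.

\step1 {\em The program.}
We make $n'$ sheets, each in its own zone $|\xi-\xi_i|\le\eps^{-3}$, where $\xi_i=i\eps^{-4}$. Fix smooth functions as follows.
\begin{itemize}
\item $h$ is odd, $h(\xi)=\xi$ for $|\xi|\le1$, $0\le h'\le1$, and $h'=0$ for $|\xi|\ge2$.
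\item $g$ is odd, $g(\xi)=\xi^{q'}$ near $0$, $0\le g'\le1/2$, and $g'=0$ for $|\xi|\ge1$.
\item $0\le\kappa\le1$ is supported in $[1,S+3]$ and equals $1$ on $[2,S+2]$.
\item $\kappa_1\ge0$ is supported in $[s_1,s_1+\eps^{10}d]$ and has integral $1$.
\end{itemize}
In the $i$th zone, and for $|\eta|\le2$, the program is to give
\[
 E=\kappa(s)h(\xi-\xi_i)+d^{-1}\kappa_1(s)B(\xi,\eta),\qquad B=-\xi+g(\xi-\xi_i)+P_i(\xi-\xi_i,\eta).
\]
Near the origin, $P_i$ is the polynomial
\[
 P_i(\xi,\eta)=\sum_{l<4q',\ j<q'}\pi_{ilj}\,\eta^l\xi^j .
\]
The parameters $\pi=(\pi_{ilj})$ range over a small ball whose radius depends only on $q$.

Such a program exists. The terms other than $P_i$ are put into $E_1$, since $\varsigma_1=0$. The degree of $P_i$ is less than $n$ and the $\varsigma_j$ are separated. By Vandermonde's determinant, $P_i$ is therefore a sum of polynomials in the single variables $\xi+\varsigma_j\eta$, with coefficients $O(|\pi|)$. We cut each of them off at a fixed large distance, and this defines $P_i$ away from the origin.

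Let $u$ be the resulting solution. It satisfies (C4)--(C6) and depends continuously on $\pi$.

\step2 {\em The compression, $0\le s\le s_1$.}
Fix $i$. Outside the zone, continue $h(\xi-\xi_i)$ by its formula and cut off $e$, so that \eqref{e:ode} is defined in all of space. The trajectories that we use start with $|\xi-\xi_i|\le1$ and $|\ups|\le\tau$, or lie on the surface below over the inner half of the zone. They move by $O(\eps^{-2})$ in $\xi$, so they do not see this modification.

The plane $\ups=0$ at $s=0$ evolves into a surface $\Sigma_i$. As long as it is a graph $\ups=\Upsilon(s,\xi,y)$,
\begin{equation}\label{e:HJ}
 \Upsilon_s+(\Upsilon+e_1)\Upsilon_\xi+e_2\Upsilon_y=\kappa h+e_3 .
\end{equation}
Let $\Upsilon_0$ be the solution for $e=0$. Along characteristics its slope $Q$ solves $\dot Q=\kappa h'-Q^2$, so $0\le Q\le1$. For $|\xi-\xi_i|\le1$ we have
\[
 \Upsilon_0=Q_0(s)(\xi-\xi_i),\qquad\dot Q_0=\kappa-Q_0^2,\qquad\int_0^{s_1}Q_0\,ds=S+O(1).
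\]

Differentiate \eqref{e:HJ}. Each derivative of $\Upsilon$, or of $\Upsilon-\Upsilon_0$, solves a linear equation along characteristics. Its damping coefficient is a positive multiple of $Q$, up to small errors, and its sources involve lower derivatives and $e$. The interval has length $O(1/\eps)$. By induction on the order and continuity in $s$, the surface remains a graph and
\begin{equation}\label{e:Ups}
 \|\Upsilon_0\|_{C^{N+2}}\le C\eps^{-C},\qquad\|\Upsilon-\Upsilon_0\|_{C^{N+2}}\le\tau^{1/7}.
\end{equation}
We now fix $N_1$ so large that $d\,\Upsilon=o(1)$ in $C^{N+2}(\xi,\eta)$.

Let $(\xi_0,y_0,\lambda)$ denote the values of $(\xi,y,\ups)$ at $s=0$, viewed as functions transported by $u$. Call a trajectory with $|\lambda|\le\tau$ {\em central} if $|\xi-\xi_i|\le1/2$ at $s=s_1$. It then satisfies $|\xi-\xi_i|\le1$ for $0\le s\le s_1$. We record four facts.

\begin{itemize}
\item[(a)] Since $0\le\kappa h'\le1$, the propagators of \eqref{e:ode} are at most $Ce^{s-\tilde s}$ between times $\tilde s\le s$.

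\item[(b)] The flow on $\Sigma_i$ has velocity $(\Upsilon+e_1,e_2)$, and $\Upsilon_\xi\ge-\tau^{1/7}$. Hence the {\em backward} flow on $\Sigma_i$ has derivatives of order at most $N$ bounded by $C\eps^{-C}$, and $y_0-y=O(\tau^{1/8})$ in $C^N$.

\item[(c)] Along any trajectory,
\[
 \frac d{ds}(\ups-\Upsilon)=-(\Upsilon_\xi+O(\tau^{1/7}))(\ups-\Upsilon).
\]
So $|\ups-\Upsilon|\le C|\lambda|$. For central trajectories, $|\ups-\Upsilon|$ is comparable to $e^{-S}|\lambda|$ at $s=s_1$. On $\Sigma_i$, the function $\log\partial_\ups\lambda$ is the integral of this smooth coefficient along backward trajectories. By (b), its Lipschitz constant on $\Sigma_i$ is $\pl1$.

\item[(d)] By (b), the curve $\xi=\xi_i$ on $\Sigma_i$ at $s=s_1$ comes from a smooth curve $\xi_0=\gamma_i(y_0)$ at $s=0$. On central trajectories the flow on $\Sigma_i$ has Jacobian comparable to $e^S$. Hence those on $\Sigma_i$ satisfy $|\xi_0-\gamma_i(y_0)|\le Ce^{-S}$.
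\end{itemize}

\step3 {\em The impulse and the choice of $\pi$.}
For $s\ge s_1$ we use the vertical coordinate $\zeta=d\ups$ and the time $\bar s=(s-s_1)/d$, which equals $1$ at $t'$. The equations become
\[
 \dot\xi=\zeta,\qquad\dot y=0,\qquad\dot\zeta=d\kappa_1B,
\]
up to errors $O(\tau^{1/7})$. The impulse lasts a time $\eps^{10}$, and $B=O(\eps^{-4})$. Hence, for $\bar s$ after the impulse, $\Sigma_i$ is $o(1)$-close in $C^{N+1}$ to the surface
\begin{equation}\label{e:model}
 (\xi,\eta)\mapsto\big(\xi+\bar sB(\xi,\eta),\ \eta,\ B(\xi,\eta)\big).
\end{equation}
The flow from $s_1$ to $t'+\tau'$ has derivatives $O'(1)$. For $\bar s\le1/4$ and $|\eta|\le1$, the surface is a graph over $(\xi,y)$ with bounded slope. At $\bar s=1$, near $\xi=\xi_i$, the surface \eqref{e:model} is a graph $\xi=\Xi_i(\eta,\zeta)$, because $B_\xi\approx-1$.

Let $z_i$ be the height at time $t'$ that corresponds to $\zeta_i=-\xi_i$. Let $(X',Z')$ be the trajectory of $u$ through $(X(t'),z_*)$ at time $t'$. Then $|\dot X'-\dot X+U|\pl\tau$ near $t'$. By (C1), the $l$th derivative of $X'$ is $\pl\delta^{2-l}$ for $l\ge2$.

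Put $t=t'-\delta\hat\eta/H$. As functions of $\hat\eta\in[-1,1]$, the coordinates of $X'(t)$ are $\xi=o(1)$ and $\eta=\hat\eta+o(1)$ in $C^N$. By (C4), the surface moves by $o(1)$ in $C^N$ during these times.

Let $\cD_i(\hat\eta,\zeta)$ be the $\xi$-coordinate of $X'(t)$ minus that of $\Sigma_i(t)$. The latter is taken at the same $y$ and at the fixed height $z$ that corresponds to $\zeta$ at time $t'$. We have shown that
\begin{equation}\label{e:D}
 \cD_i=-\Xi_i+o(1)\quad\mbox{in }C^N\mbox{ near }(0,\zeta_i),\mbox{ uniformly in }\pi .
\end{equation}

For $\pi=0$ we have $\Xi_i=-(\zeta-\zeta_i)^{q'}+O(|\zeta-\zeta_i|^{q'+1})$. The first variation of $\Xi_i$ in $\pi$ is $P_i/(1-g')$, evaluated at the point $\xi-\xi_i=-(\zeta-\zeta_i)+O(|\zeta-\zeta_i|^{q'})$. Consider the continuous map
\[
 \pi\mapsto\Big(\partial_{\hat\eta}^l\partial_\zeta^j\cD_i(0,\zeta_i)\Big)_{i\le n',\ l<4q',\ j<q'}.
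\]
By \eqref{e:D}, it equals a fixed invertible linear map up to $O(|\pi|^2)+o(1)$. Brouwer's theorem gives a zero with $|\pi|=o(1)$. We fix this $\pi$. Taylor's formula then gives
\begin{equation}\label{e:flat}
 \cD_i=(1+o(1))(\zeta-\zeta_i)^{q'}\big(1+O(|\hat\eta|+|\zeta-\zeta_i|)\big)+O(|\hat\eta|^{4q'}),
\end{equation}
where the first factor is a constant. Thus $\Sigma_i$ contains, to high order, the vertical line over $X'(t)$ near the height $z_i$, for all $t$ near $t'$.

\step4 {\em Verification of (P1) and (P2).}
Take $t_*'=t'$, the trajectory $(X',Z')$, and $z_*'=z_1$. The temperature vanishes in the required cylinder by (C6).

Near $(t',X'(t'),z_i)$, let $\varphi_i(t,x,z)$ be the $\xi$-coordinate of the point minus that of $\Sigma_i(t)$. Multiply it by a constant so that $\nn_i=\nabla\varphi_i(t',X'(t'),z_i)$ satisfies $\nn_i\cdot\sigma'=1$. This is possible by the orthogonality that we now derive.

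The surface moves with the fluid. By \eqref{e:flat}, both $\partial_z\varphi_i$ and $(\partial_t+\dot X'\cdot\nabla)\varphi_i$ vanish at this point. Hence
\[
 \nn_i\perp\dot X'(t')-v(t',X'(t'),z_i).
\]
In particular $\nn_1\cdot U'=0$ and $\nn_i=\nn_1+o(1)$. Also
\[
 \nn_i\cdot U'=\nn_i\cdot\big(v(t',X',z_i)-v(t',X',z_1)\big)=(z_i-z_1)(\nn_1\cdot\sigma+o(1)).
\]
The $z_i$ are equally spaced. Put $H'=(z_2-z_1)\,\nn_1\cdot\sigma$ and $\varsigma_i'=\nn_i\cdot U'/H'$. Then $\delta\le|H'|\le\delta^{1/2}$, and (P1) follows. In the coordinates of the new stage,
\begin{equation}\label{e:ridge}
 \nn_i\cdot(x-X'(t))=\delta'(\xi'+\varsigma_i'\eta').
\end{equation}

We define three labels, all transported by $u$:
\[
 \ell_i=\frac{\lambda}{g_i\delta'},\qquad a_i=t'+\frac{y_0-y_{0,i}}{k_i},\qquad m_i=\frac{\xi_0-\gamma_i(y_0)}{b'^{1/2}} .
\]
The constants refer to the point $(t',X'(t'),z_i)\in\Sigma_i$. There $\nabla_3\lambda=g_i\nabla_3\varphi_i$ and $y_0=y_{0,i}$. The number $k_i$ is the derivative in $t$ of $y_0$ at the point of $\Sigma_i(t)$ that has the height $z_i$ and the same $y$ as $X'(t)$. By (b), $k_i=-(1+o(1))/\delta$. By (c), $|g_i|\delta'$ equals $b'$ up to powers of $K'$.

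Let $\cA'$ be the union over $i$ of the sets of initial points whose trajectories are in the $i$th zone at $s=0$ and satisfy
\[
 |\ell_i|\le2W',\qquad|m_i|\le2,\qquad\tfrac34\le\rho'(a_i-t')\le s_1'+\tfrac3{32}d' .
\]
At $s=0$, each piece is a tube of length $O'(\tau')$ and radius $O'(b'^{1/2})$ around the curve $\gamma_i$. Its trajectories have $y=o(1)$ afterwards.

By (C5) and (C1), the flow near these tubes has derivatives $O'(1)$ between any two times in $[-T_0,t_*]$. Together with (a) and Step~3, this proves (P2), with $\Lambda'=1$ for $s\le0$ and $\Lambda'=e^{\min(s,S)}$ for $s\ge0$.

\step5 {\em Verification of (P3).}
Let $\varrho=K'^Cb'^{1/2}$, with $C$ large, and $\alpha=\varrho^{1/3}$. We show that $\cS'(t)$ has volume $O'(\varrho)$ and that the integral in \eqref{e:cross} is $O'(\alpha)$. This suffices, since $b'^{1/2}=\tau'^{500}$. There are three periods.

For $t\le t_*$, each piece of $\cS'(t)$ lies within $\varrho$ of a material curve $c(t,\omega)$, with parameter $\omega$. The curve has $C^3$ norm $O'(1)$, and $|c_\omega|^{-1}=O'(1)$. Denote its horizontal and vertical parts by $c^h$ and $c^z$. For any $Y$,
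\[
 |\cS'(t)|_{Y(t)}\pl'\big|\{\omega:|c^h(t,\omega)-Y(t)|\le2\varrho\}\big| .
\]
By Lemma~\ref{l:el}(b), the part of this set where $|c^h_\omega|\ge\alpha$ has measure $O'(\varrho/\alpha^2)$. Where $|c_\omega^h|\le\alpha$, we have
\[
 \partial_tc_\omega^h=v_zc_\omega^z+(c_\omega^h\cdot\nabla)v,
\]
and the modulus of this vector is at least $K'^{-C}$, because $|v_z|\ge1$. By the same lemma, for each $\omega$ this happens for a total time $O'(\alpha)$. So the first period contributes $O'(\alpha)$, for every $Y$.

From $t_*$ until $\bar s=1/4$, fact (c) and Step~3 show that each piece of $\cS'(t)$ lies within $\varrho$ of a graph over the horizontal plane with slope $O'(1)$. Hence $|\cS'(t)|_x=O'(\varrho)$ for all $x$. In the last period, $\cS'(t)$ is contained in the image of such a set under a flow with derivatives $O'(1)$. This also proves the bound on the volume.

For $\bar s\ge1/4$, the set $\cS'(t)$ lies over the disc $|x-X(t)|\le\delta\eps^{-C}\ll W\delta$. By (C6), the trajectories from earlier seeds stay away from these columns. A curve as in the last statement of (P3) moves relative to $X$ with velocity close to $-U$. So it is also outside this disc for $t\le t'-\delta^{1/2}$.

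It remains to consider a trajectory from $\cA'$ in the last period. At time $\bar s=1/4+\omega$, take the point of its column whose $\zeta$-coordinate exceeds that of the trajectory by $r_1$. Flow this point back to $\bar s=1/4$, and call the result $\Pi(\omega,r_1)$. In the coordinates $(\xi,y,\zeta)$ the velocity is $(\zeta,0,0)+O(\tau^{1/7})$, so
\[
 \partial_{r_1}\Pi=(-\omega,0,1)+o(1),\qquad\partial_\omega\Pi=r_1\big((-1,0,0)+o(1)\big).
\]
Let $\zeta=\mathcal Z(\xi,y)$ be the equation of any one of the surfaces at $\bar s=1/4$, extended with bounded slope. For $\phi=(\zeta-\mathcal Z)\circ\Pi$ we get
\[
 \partial_{r_1}\phi=1+\omega\mathcal Z_\xi+o(1),\qquad\partial_\omega\phi=r_1(\mathcal Z_\xi+o(1)).
\]
Hence $|\nabla\phi|\ge c\min(1,|r_1|)$. Points within $b'^{1/2}$ of the corresponding piece of $\cS'$ have $|\phi|\le\varrho$. We treat $|r_1|\le\alpha$ trivially and apply Lemma~\ref{l:el}(b) elsewhere. This gives the bound $O'(\alpha+\varrho/\alpha^2)$, and (P3) follows.

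\step6 {\em Verification of (P4) and (P5).}
Consider first a point with $|x-X'(t)|\le W'\delta'$ that is within $O'(W'\delta')$ of $\Sigma_i$ and within $O'(\tau')$ of $(t',X'(t'),z_i)$. We claim that
\begin{equation}\label{e:labels}
\begin{gathered}
 \ell_i=\frac{\nn_i\cdot(x-X'(t))+c_i(z-z_i)^{q'}}{\delta'}+O'(W'\tau'),\\
 a_i=t+O'(\tau'^2+|z-z_i|),\qquad m_i=o(1),
\end{gathered}
\end{equation}
where the constants $c_i$ and $1/c_i$ are $O'(1)$.

By (a) and Step~3, the backward flow to $s=0$ has first derivatives $O'(e^S)$ and second derivatives $O'(e^{2S})$. So passing from the point to the nearest point of $\Sigma_i$ changes $(\xi_0,y_0)$ by $O'(W'b')$. Also $\lambda$ agrees with its linearization there, up to a relative error $O'(W'b')$. By (c), the ratio of the gradients of $\lambda$ and $\varphi_i$ on this part of $\Sigma_i$ is $g_i(1+O'(\tau'))$. Thus $\ell_i=\varphi_i/\delta'+O'(W'\tau')$. The formula for $\ell_i$ now follows from \eqref{e:flat}, since $\tau'^{4q'}=\delta'^2$. The formula for $a_i$ follows from (b), and that for $m_i$ from (d).

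Now take a point of the $i$th piece of $\Phi_t\cA'$ with $|x-X'(t)|\le W'\delta'$ and $t\ge t'-\delta^{1/2}$. Its $y$-coordinate is $o(1)$. Hence $|t-t'|=o(\delta)$, and its $\xi$-coordinate is $o(1)$.

By \eqref{e:model}, that $\xi$-coordinate is $g(\xi-\xi_i)+o(1)$, where $\xi$ is the position at $s=s_1$. So the trajectory is central and $\zeta-\zeta_i=o(1)$. By (c), the point is within $O'(W'\delta')$ of $\Sigma_i$. Therefore $\cD_i=O'(W'\delta')$.

On $\cA'$ we have $y_0-y_{0,i}=O'(\tau')$. By (b), this gives
\[
 |\hat\eta|\le C|t-t'|/\delta\le o(1)|\zeta-\zeta_i|+O'(\tau').
\]
Inserting this into \eqref{e:flat}, we find $|\zeta-\zeta_i|^{q'}\pl'W'\delta'$. Hence
\begin{equation}\label{e:heights}
 |z-z_i|\pl'\tau'^2W'^{1/q'}\le\tau'^{19/10},\qquad|t-t'|\pl'\tau' .
\end{equation}
So \eqref{e:labels} applies, and $\rho'(t-t')=\rho'(a_i-t')+O'(\tau'^{9/10})$. This proves (P4).

For (P5), consider the operator
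\[
 \mathcal I\phi(\xi)=\int_\R\phi(\xi+\omega^{q'})\,d\omega=\frac1{q'}\int_\R\phi(\xi+\ell)\,|\ell|^{1/q'-1}d\ell .
\]
It is a positive multiple of $|\partial_\xi|^{-1/q'}$. Given a program $E_i'$ for stage $k+1$, the functions $\mathcal I^{-1}E_i'$ are smooth, and they are $O'(|\ell|^{-1-1/q'})$ for $|\ell|\ge2K'$. Let $\chi_0$ be a cutoff, equal to $1$ on $[-1/2,1/2]$ and supported in $[-1,1]$. Put
\[
 F_i(s,\ell)=\chi_0(\ell/W')\,\mathcal I^{-1}E_i'(s,\ell).
\]
Then $\mathcal IF_i=E_i'+O'(1/W')$ for $|\xi|\le CK'$. Define
\begin{equation}\label{e:seed}
 \hat\theta'=\sum_{i=1}^{n'}A_i\,F_i\big(\rho'(a_i-t'),\ell_i\big)\,\chi_0(m_i).
\end{equation}

In the columns of $\cB'$, the $i$th term is supported at the heights \eqref{e:heights}. There we substitute \eqref{e:labels} and \eqref{e:ridge}. Let $G_i$ be the kernel of $G$ at $(Z'(t'),z_i)$, which is close to $1/16$. We obtain
\[
 G\hat\theta'=\sum_iA_iG_i\Big(\frac{\delta'}{|c_i|}\Big)^{1/q'}\Big[E_i'(s',\xi'+\varsigma_i'\eta')+O'(\tau'^{1/4})\Big]\quad\mbox{in }\cB'.
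\]
Choose $A_i$ so that the factor in front of the bracket equals $-\nu\rho'^2\delta'$. Since $\delta'^{1/q'}=\tau'^2$, we have $A_i=O'(A')$.

Finally, evaluate \eqref{e:seed} at $t=-T_0$. There the functions $b'\ell_i$, $a_i$ and $b'^{1/2}m_i$ form local coordinates. Their derivatives up to order $N$, and the inverse of their Jacobian matrix, are $O'(1)$. Each piece of the support has diameter $O'(\tau')$. Replace these three functions by their Taylor polynomials of degree $2001$ at a point of that piece, keeping only the part of the support near this point. The labels change by $O'(b')$, which does not affect the preceding estimates. The resulting function $\vartheta_{k+1}$ has the bounds in (P5) for derivatives of {\em every} order, and its support has the required margin in $\cA'$.
\end{prf}

\section{Finite time blow-up}\label{s:blow}

We can now state and prove the main result.

\begin{thrm}\label{t:main}
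Let $\nu,\mu>0$, $f\in\R$ and $\varepsilon_0>0$. There are $T\in(0,\infty)$ and a solution of \eqref{e:v}--\eqref{e:bc} with $v,w,\theta\in C^\infty([0,T)\times\overline\Omega)$, such that
\[
 \sup_{t<T}\|\theta(t)\|_\infty\le\varepsilon_0,\qquad\sup_{t<T}\big(\|v(t)\|_{C^1}+\|w(t)\|_\infty\big)<\infty,
\]
and
\[
 \limsup_{t\uparrow T}\|\nabla\theta(t)\|_\infty=\limsup_{t\uparrow T}\|\theta(t)\|_{H^2}=\infty .
\]
No solution in $L^\infty(0,T;H^2)$ has the same initial data.
\end{thrm}

\begin{prf}
\step1 Take $\delta_0$ small. The sequence $\delta_k$ does not depend on the $q_k$, and it tends to zero. We can therefore let $q_k$ increase from $2001$ to infinity so slowly that $\delta_{\max(k-2,0)}\le\delta_*(q_k)$ for all $k$.

Theorems~\ref{t:add} and \ref{t:next} give solutions $(u^k,\theta^k)$ of \eqref{e:aux} on $[-T_0,t_k+\tau_k]$. The intervals $[t_k,t_k+\tau_k]$ are nested. Let $T$ be their common point.

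By (C2), the sequence $(u^k,\nabla_3v^k,\theta^k)$ converges uniformly on $[-T_0,T]\times\overline\Omega$. The limit $(u,\theta)$ satisfies $\|\theta\|_\infty\le\varepsilon_0$ if $\delta_0$ is small.

For $t\le t_{k-1}$ we have $M=1/b$ at stage $k$. Let $m_k=\lfloor q_k/1000\rfloor$ and $J=10^4q_k$, so that $b^{-m_k}\le\delta^{-1/2}$. Interpolation between (C1) and (C2) gives
\[
 \|(u^k-u^{k-1},\theta^k-\theta^{k-1})\|_{C^{m_k}([-T_0,t_{k-1}]\times\overline\Omega)}\pl A^{1-m_k/J}b^{-m_k}\le\delta_k^{1/4}.
\]
Since $m_k\to\infty$ and $t_k\uparrow T$, the limit is a $C^\infty$ solution of \eqref{e:aux} on $[-T_0,T)$.

For $t\ge t_1$ we have $F=0$ and $\chi=1$. We take $t_1<T$ as the initial time. The restriction of the limit to $[t_1,T)$ is then a smooth solution of the unforced system \eqref{e:v}--\eqref{e:bc}.

\step2 Consider stage $k\ge1$ at the time $s=2$ and the height $z=Z(t)$. By (P5) and (C2), in the first zone and for $|y|\le1$,
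\[
 G\theta=G\theta^{k-1}-\nu\rho^2\delta\big(h(\xi-\xi_1)+o(1)\big).
\]
Here we have used that the later stages change $\theta$ by $o(\delta)$.

Take the second difference with step $2$ in $\xi$, at the points $\xi,\xi+2,\xi+4$, where $|\xi-\xi_1|\le1/4$. That of $G\theta^{k-1}$ is $\pl\delta^2$. That of $h$ has modulus at least $1/2$. So the second difference of $G\theta$ has modulus at least $c\rho^2\delta$ on a set of $x$ of area at least $c\delta^2$. At this time, therefore,
\[
 \|\nabla\theta\|_\infty\ge c\rho_k^2,\qquad\|\theta\|_{H^2}\ge c\,\|\nabla^2G\theta(\cdot,Z)\|_{L^2(\T^2)}\ge c\rho_k^2 .
\]
These times tend to $T$, and $\rho_k\to\infty$. The last assertion of the theorem follows from Lemma~\ref{l:loc}(b) with $\kappa=0$.
\end{prf}

The diffusive equations have global $H^2$ solutions \cite{CT07,Ju}. The theorem shows that their bounds must degenerate with the diffusivity, even on a finite time interval and for fixed smooth data.

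\begin{coro}
Take the data and the time $T$ of Theorem~\ref{t:main}. For $\kappa>0$, let $(v^\kappa,\theta^\kappa)$ be the solution with heat diffusivity $\kappa$ and with $\theta_z^\kappa=0$ at $z=0,1$. Then
\[
 \lim_{\kappa\downarrow0}\ \sup_{0\le t\le T}\|\theta^\kappa(t)\|_{H^2}=\infty .
\]
\end{coro}

\begin{prf}
By Lemma~\ref{l:loc}(b), $\theta^\kappa(t)\to\theta(t)$ in $L^2$ for each $t<T$. Hence $\liminf_{\kappa\downarrow0}\|\theta^\kappa(t)\|_{H^2}\ge\|\theta(t)\|_{H^2}$, and the right side is unbounded as $t\uparrow T$.
\end{prf}

\end{document}
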